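# Exit Time Moments and the Shape of a Domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be a bounded domain with smooth boundary in Euclidean space. We study how much of $D$ can be recovered from the integrated exit time moments of Brownian motion, or equivalently from the heat content. We prove that a generic planar domain is determined by its moments up to congruence, among all smooth planar domains. We also prove that in every dimension $n\ge16$ there are strictly convex domains which have the same moments and different Dirichlet spectra.

## 1: Introduction

Let $D\subset\mathbb R^n$ be a *domain*, by which we mean a bounded connected open set with $C^\infty$ boundary. Let $W_t$ be Brownian motion, with generator $\frac12\Delta=\frac12\sum\partial_i^2$, and let $\tau$ be its first exit time from $D$. The *moment spectrum* of $D$ is the sequence

$$\operatorname{mspec}(D)=\{A_k\}_{k\ge0},\qquad A_k=\int_D E^x[\tau^k]\,dx. \tag{1.1}$$

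McDonald and Meyers [MM] showed that $\operatorname{mspec}(D)$ determines the heat content $\int_DP^x(\tau>t)\,dx$, together with those Dirichlet eigenvalues whose eigenspaces are not orthogonal to the constants. Their Theorem 1.3 states that for generic $D$ it determines the whole Dirichlet spectrum $\operatorname{spec}(D)$. Boulard [B] found a gap in the transversality step and gave a complete proof, noting that the required genericity statement is implicit in [CCG].

These results recover spectral data. Apart from extremal shapes such as the ball, recovery of the domain itself is known, as far as we are aware, only within finite dimensional families. The heat content determines a triangle among triangles [MeM], and there are similar results for parallelograms and acute trapezia (cf. [EGW] for these and for recent work).

Let $\mathcal D$ be the set of planar domains, with the $C^\infty$ topology on boundaries. Normal graphs identify $\mathcal D$ locally with a Fréchet space, so it is a Baire space. A property is *generic* if it holds on a residual set, that is, on a set containing a countable intersection of dense open sets. Our first result is the following.

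**Theorem 1.1.** *There is a residual set $\mathcal G\subset\mathcal D$ with the following property. If $D\in\mathcal G$ and $\tilde D$ is any planar domain with $\operatorname{mspec}(\tilde D)=\operatorname{mspec}(D)$, then $\tilde D$ is congruent to $D$.*

No genericity is asked of $\tilde D$. Neither domain is assumed to be convex, analytic, symmetric or simply connected.

To prove Theorem 1.1 we add a very small oscillation of frequency $\omega$ to the curvature of one boundary curve. The heat content asymptotics of [BG] force any domain with the same moments to carry an oscillation of the same frequency and size. The Laplace transform of the heat content, evaluated at a complex point, then gives the distribution of curvature on that curve. A second oscillation upgrades the distribution to the curve itself. Exponentially small terms fix the relative positions of the curves.

Several ingredients have classical sources. The boundary integral expansion goes back to Balian and Bloch [BB]. Bounding curvature by the leading terms of heat invariants is an idea of Melrose (cf. [OPS], and [BGK] for heat content). The scaling in Lemma 3.3 is the Airy scaling of diffraction theory, and the recognition of a curve from its curvature signature is Cartan's method (cf. [COSTH]).

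It is natural to ask whether the moments determine every domain, or at least its spectrum. There are counterexamples among Riemannian manifolds and for mixed boundary conditions ([G], [BDK]). Our second result shows that the answer is also negative for convex Euclidean domains.

**Theorem 1.2.** *For every $n\ge16$ there are strictly convex domains $D^\pm\subset\mathbb R^n$, bounded by quartic hypersurfaces and arbitrarily close to the unit ball, such that $\operatorname{mspec}(D^+)=\operatorname{mspec}(D^-)$ and $\operatorname{spec}(D^+)\ne\operatorname{spec}(D^-)$.*

Thus genericity cannot be removed from Theorem 1.3 of [MM]. The examples use the inequivalent Clifford systems of Ferus, Karcher and Münzner [FKM] (cf. [R], and [S] for the link between heat flow and isoparametric geometry). We do not know whether Theorem 1.1 holds for $n\ge3$, nor whether noncongruent domains with the same moments exist for $2\le n\le15$.

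## 2: Boundary flux and local invariants

In Sections 2–4 all domains are planar. We write $s$ for arclength, $\nu$ for the outward normal, $\kappa$ for the curvature (positive for a disc), and $\|\cdot\|$ for the $L^2$ norm. For $\operatorname{Re}z>0$, let $u$ solve $\Delta u=z^2u$ in $D$ with $u=1$ on $\partial D$. Let $\Lambda$ be the Dirichlet-to-Neumann map of this equation, and set

$$w=\partial_\nu u=\Lambda1,\qquad N(z)=\int_{\partial D}w\,ds .$$

Since $u(x)=E^x[e^{-z^2\tau/2}]$ for $z>0$, we have for small $z$

$$N(z)=z^2\int_Du\,dx=z^2\sum_{k\ge0}\frac{A_k}{k!}\Big(-\frac{z^2}2\Big)^k. \tag{2.1}$$

By analytic continuation, two domains have the same moment spectrum exactly when they have the same function $N$. We call such domains *partners*.

Let $\mathcal D_j$ be the set of domains contained in $\{|x|\le j\}$ whose boundary is touched at every point, from each side, by an open disc of radius $1/j$ that misses the boundary. Every domain lies in some $\mathcal D_j$. Constants below may depend on $j$. We give $\kappa^{(l)}$ weight $l+1$.

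**Proposition 2.1.** *There are universal polynomials $P_m$ in $\kappa,\kappa',\dots$, homogeneous of weight $m$, with $P_0=1$ and an even number of derivatives in each monomial, for which the following holds. Suppose that $D\in\mathcal D_j$ and $\operatorname{Re}z\ge C_0|z|^{1/3}$, where $C_0=C_0(j)$ is large. Suppose also that $1\le B\le|z|$ and $\|\kappa^{(l)}\|_\infty\le C_lB^l$ for $l\le m_0+2$. Then*

$$\Big|w-\sum_{m<m_0}z^{1-m}P_m\Big|\le C|z|^3\,(B/|z|)^{m_0}. \tag{2.2}$$

*Proof.* Let $G(x)=K_0(z|x|)/2\pi$. Green's formula gives
$$u(x)=1+\int_{\partial D}G(x-y)w(y)\,ds_y-z^2\int_DG(x-y)\,dy.$$
Taking the normal derivative, we obtain

$$w-2\mathcal Kw=2z^2b, \tag{2.3}$$

where
$$\mathcal Ka(x)=\int\partial_{\nu_x}G(x-y)\,a(y)\,ds_y,\qquad b(x)=\int G(x-y)\,\nu_x\cdot\nu_y\,ds_y .$$

Put $\rho=|x-y|$ and $\sigma=\operatorname{Re}z$. Since $|(x-y)\cdot\nu_x|\le C\rho^2$, the kernel of $\mathcal K$ is bounded by $C(1+|z\rho|^{1/2})e^{-\sigma\rho}$. The norm of $\mathcal K$ on $L^\infty$ is therefore at most $C(\sigma^{-1}+|z|^{1/2}\sigma^{-3/2})$, which is less than $1/4$ if $C_0$ is large.

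Points $y$ at a fixed distance from $x$ contribute $O(|z|^{-\infty})$. Near $x$ we use the chord length $\rho$ as the variable on each side. Both integrals then take the form $\int_0^\infty g(z\rho)\alpha(\rho)\,d\rho$, with $g(t)=tK_1(t)$ or $g(t)=K_0(t)$. The amplitude $\alpha$ is smooth, compactly supported and independent of $z$. Each derivative of $\alpha$ costs a factor $O(B)$, provided the same is true of $a$.

Set $g_0=g$ and $g_{l+1}(t)=\int_0^\infty g_l(t+r)\,dr$. For $l\ge1$ we have $g_l(t)=O(1+|t|^{1/2})$ in the right half plane, so integration by parts gives

$$\int_0^\infty g(z\rho)\alpha(\rho)\,d\rho=\sum_{l<J}g_{l+1}(0)\,\alpha^{(l)}(0)\,z^{-l-1}+O\big(|z|^{1/2-J}\|\alpha^{(J)}\|_\infty\big). \tag{2.4}$$

Thus $\mathcal K\sim\sum_{l\ge1}z^{-l}\mathcal K_l$ and $2z^2b\sim\sum_{l\ge0}z^{1-l}b_l$, with $b_0=1$. The differential operators $\mathcal K_l$ and polynomials $b_l$ are universal. They have weight $l$ by scaling, and they are unchanged when $s$ is reversed. Hence (2.3) has a unique formal solution $\sum z^{1-m}P_m$, of the stated form. By (2.4), its truncation solves (2.3) with the error allowed in (2.2). Inverting $1-2\mathcal K$ finishes the proof. ∎

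Set $I_m=\int P_m\,ds$. Then $N(z)\sim\sum I_mz^{1-m}$ as $z\to+\infty$, so partners have the same $I_m$. In particular they have the same perimeter $I_0$.

We next recall Hadamard's formulas (cf. [HP]). Suppose the boundary moves as $\gamma_t=\gamma+tV$, and put $\varphi=V\cdot\nu$. Then $\partial_tu=-w\varphi$ on the boundary. Since $N=\int_D(\nabla u\cdot\nabla u+z^2u^2)$,

$$\partial_tN=\int(z^2-w^2)\,\varphi\,ds. \tag{2.5}$$

Let $V^\top$ be the tangential component of $V$. The derivative of $w$ along the motion is $-\Lambda(w\varphi)+(z^2-\kappa w)\varphi+w'V^\top$. Therefore

$$\partial_t^2N=2\int w\varphi\,\Lambda(w\varphi)\,ds-2\int w\varphi\,\big[(z^2-\kappa w)\varphi+w'V^\top\big]ds+\int(z^2-w^2)\,\partial_t(\varphi\,ds), \tag{2.6}$$

where $|\partial_t(\varphi\,ds)|\le|V||V'|\,ds$. Integrating (2.5) in $t$ and letting $z\to+\infty$, we also get

$$\partial_tI_m=\int E_m\varphi\,ds,\qquad\text{where}\quad\sum z^{1-m}E_m=z^2-\Big(\sum z^{1-m}P_m\Big)^2 . \tag{2.7}$$

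**Lemma 2.2.** *For $k\ge2$,*

$$I_{2k+2}=c_k\int(\kappa^{(k)})^2ds+d_k\int\kappa^2(\kappa^{(k-1)})^2ds+R_k,\qquad c_k\ne0. \tag{2.8}$$

*Here $R_k$ is a combination of integrals of monomials with at least four factors, at most $2k-2$ derivatives in all, and at most $k-2$ derivatives on any factor. On $\mathcal D_j$, the quantities $1+\|\kappa\|_{H^k}^2$ and $1+|I_{2k+2}|$ are comparable.*

*Proof.* Each monomial of $P_{2k+2}$ has an even number of factors. If its highest derivative has positive order and occurs only once, an integration by parts lowers that order. Repeating this step gives the form (2.8).

To see that $c_k\neq0$, linearize (2.3) at a straight boundary with normal displacement $\varphi$. To first order $b$ is unchanged and $\kappa=-\varphi''$, while
$$w=z+\frac{z^2}{\pi}\int_{\mathbb R}\frac{K_1(z|t|)}{|t|}\big(\varphi(s+t)-\varphi(s)-t\varphi'(s)\big)\,dt .$$
In the Taylor expansion, every $\varphi^{(2l)}$ with $l\ge1$ has a positive coefficient. So $P_{2k+3}$ has a nonzero part linear in $\kappa$, and by (2.7) so does $E_{2k+2}$. Only the first term of (2.8) can produce such a part.

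Finally, since $|\kappa|\le j$, the Gagliardo–Nirenberg inequalities bound the last two terms of (2.8) by $C(1+\|\kappa\|^2_{H^{k-1}})$. The last claim follows by interpolation. ∎

**Corollary 2.3.** *Suppose that $D_i\to D$ in $\mathcal D$ and that $\tilde D_i\in\mathcal D_j$ is a partner of $D_i$. Then a subsequence of $\tilde D_i$ converges in $\mathcal D$ to a partner of $D$ lying in $\mathcal D_j$.*

*Proof.* Lemma 2.2 bounds every derivative of the curvature of $\tilde D_i$. The tangent discs keep the limiting boundary embedded, and $N(z)$ is continuous on $\mathcal D$. ∎

## 3: Marked domains

Fix a domain $D_0$ with curvature $\kappa_0$, a boundary component $\Gamma$ of length $L$, and an integer $M\ge40$ divisible by $4$. Let $\omega\to\infty$ through multiples of $2\pi/L$, and put $h=1/\omega$ and $\varepsilon=h^M$.

**Definition 3.1.** A sequence of domains $D_\omega$ is *marked on $\Gamma$* if the following hold. Its boundaries converge to $\partial D_0$ in $C^{M+1}$, and the lengths of corresponding components differ by $O(\varepsilon^2)$. After arclength is rescaled so that these lengths agree, its curvature is

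$$\kappa_0+\varepsilon\,1_\Gamma\cos\omega s+O(\varepsilon^2)\quad\text{in every }C^k. \tag{3.1}$$

To construct such a sequence, replace the tangent angle $\theta_0$ of $\Gamma$ by
$$\theta=\theta_0+h\varepsilon\sin\omega s+t_1\cos\theta_0+t_2\sin\theta_0.$$
At $t_1=t_2=0$ we have $\int e^{i\theta}ds=O(\varepsilon^2)$. The derivative of this integral in $(t_1,t_2)$ is invertible, so the curve closes for some $t_1,t_2=O(\varepsilon^2)$. By a further perturbation, a marked sequence can be chosen inside any dense subset of $\mathcal D$.

Fix a marked sequence, and take $j$ so large that $D_\omega\in\mathcal D_j$. A *sequence of partners* is a sequence $\tilde D_\omega\in\mathcal D_j$ in which $\tilde D_\omega$ is a partner of $D_\omega$. One example is $D_\omega$ itself. In this section $\kappa$ refers to an arbitrary sequence of partners, and we pass to subsequences freely.

By Lemma 2.2 and (3.1),

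$$\|\kappa\|_{H^k}=O(1+\omega^{k-M})\quad\text{for every }k. \tag{3.2}$$

We may therefore assume that the boundaries converge in $C^{M+1}$. We denote the limiting curvature by $\kappa_\infty$. Set
$$X=-h^2\partial_s^2-1,\qquad\psi_l=\varepsilon^{-1}(h\partial_s)^l\kappa .$$
For $l\ge M$, the functions $\psi_l$ are bounded in $L^2$.

**Lemma 3.2.** *For $l\ge M+2$ we have $\|X\psi_l\|=O(h)$, and the measures $\psi_l^2\,ds$ converge weakly to a measure $\mu$ independent of $l$. If*
$$\int\kappa_\infty^2\,d\mu=\tfrac12\int_\Gamma\kappa_0^2\,ds,$$
*then on each component $\mu$ is a constant multiple of arclength.*

*Proof.* Let $k\ge M+2$. In a monomial of $R_k$, estimate the two highest derivatives in $L^2$ and the others by $\|\kappa^{(i)}\|_\infty=O(1+\omega^{i+1-M})$. If all the others have order less than $M$, the result is $O(\omega^{2k-4-2M})$. Otherwise it is $O(\omega^{2k-2-2M-(M-1)})$, which is smaller. Thus

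$$\frac{I_{2k+2}}{c_k\varepsilon^2\omega^{2k}}=\|\psi_k\|^2+h^2\frac{d_k}{c_k}\int\kappa^2\psi_{k-1}^2\,ds+O(h^4). \tag{3.3}$$

Note that $\|X\psi_l\|^2=\|\psi_{l+2}\|^2-2\|\psi_{l+1}\|^2+\|\psi_l\|^2$. Taking a second difference in (3.3), we find constants $e_i$ such that

$$\|X\psi_l\|^2+h^2\sum_{i=0}^2e_i\int\kappa^2\psi_{l+i-1}^2\,ds \tag{3.4}$$

is the same for $\tilde D_\omega$ and $D_\omega$, up to $O(h^4)$. For $D_\omega$, (3.1) gives $\|X\psi_l\|=O(h^2)$. The first claim follows.

If $a$ is bounded in $C^1$, integration by parts now gives $\int a\psi_{l+1}^2=\int a\psi_l^2+O(h)$. So the weak limit $\mu$ does not depend on $l$. For $D_\omega$ it equals $\frac12ds|_\Gamma$.

Under the last hypothesis, the coefficients of $h^2$ in (3.4), with $l=M+3$, have the same limit for both sequences. Hence $\|X\psi_l\|=o(h)$. Therefore
$$(\psi_l^2+\psi_{l+1}^2)'=-2\omega\,\psi_{l+1}X\psi_l\longrightarrow0\quad\text{in }L^1 .$$
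The measures $(\psi_l^2+\psi_{l+1}^2)\,ds$ converge to $2\mu$, so $\mu$ has constant density on each component. ∎

To compute the moments of $\kappa_\infty$ with respect to $\mu$, we use complex values of $z$. Define $a_0=1$ and

$$2a_k=(4-3k)\,a_{k-1}-\sum_{i=1}^{k-1}a_ia_{k-i}. \tag{3.5}$$

Then $a_1=\frac12$, and by induction $(-1)^{k-1}a_k>0$ for $k\ge1$. In particular no $a_k$ vanishes.

**Lemma 3.3.** *Consider domains in $\mathcal D_j$ whose curvature is bounded in $C^2$, and functions $f$ on their boundaries with $\|f\|=O(1)$ and $\|Xf\|=O(h^{9/10})$. Fix $\zeta\ge1$ and $k_0\geq1$, and put $z=i\omega+\zeta\omega^{1/3}$ and $\beta=e^{i\pi/4}\sqrt{2\zeta}$. As $\omega\to\infty$,*

$$\omega^{-2/3}\int f\Lambda f\,ds=\sum_{k<k_0}a_k\beta^{1-3k}\int\kappa^kf^2\,ds+O(|\beta|^{1-3k_0})+o(1), \tag{3.6}$$

*where the constant in $O(\cdot)$ does not depend on $\zeta$.*

*Proof.* Let $y_0=e^{-\beta x}$. For $k\geq1$, let $y_k$ be the decaying solution of
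$$y_k''-\beta^2y_k=2xy_{k-1},\qquad y_k(0)=0.$$
Then $y_k=\beta^{-3k}p_k(\beta x)e^{-\beta x}$ for universal polynomials $p_k$.

Treat $\kappa$ as a formal constant and put $y=\sum\kappa^ky_k$. The series $q=-y'/y$ solves $q^2-q'=\beta^2+2\kappa x$. This equation has only one solution that starts with $\beta$ and has coefficients polynomial in $x$. By (3.5), that solution is $\sum a_k\kappa^k(\beta^2+2\kappa x)^{(1-3k)/2}$. Hence $-y_k'(0)=a_k\beta^{1-3k}$.

Let $r$ be the distance to the boundary, let $x=\omega^{2/3}r$, and let $\chi$ be a cutoff equal to $1$ near $r=0$. Put
$$U=\chi(r)f(s)\sum_{k<k_0}\kappa(s)^ky_k(x),\qquad F=(z^2-\Delta)U .$$
With $J=1-\kappa r$, we have $\Delta=J^{-1}\partial_rJ\partial_r+(J^{-1}\partial_s)^2$. Also $-f''=\omega^2(f+Xf)$ and $\|f'\|=O(\omega)$. Therefore $z^2-\Delta$ acts on $U$ as
$$\omega^{4/3}\big(-\partial_x^2+\beta^2+2\kappa x\big),$$
up to an error of size $o(\omega)$ in $L^2(D)$. The largest error comes from $\omega^2Xf$ and is $O(\omega^{2-9/10-1/3})$. It follows that
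$$\|U\|\le C\omega^{-1/3}|\beta|^{-1/2},\qquad\|F\|\le C\omega|\beta|^{3/2-3k_0}+o(\omega).$$

Let $U_f$ be the exact solution with boundary value $f$. The resolvent bound for the Dirichlet Laplacian gives $\|U-U_f\|\le\|F\|/|\operatorname{Im}z^2|$, and $|\operatorname{Im}z^2|=|\beta|^2\omega^{4/3}$. By Green's formula,
$$\int f\Lambda f\,ds=\int f\,\partial_\nu U\,ds+\int_DU_fF\,dx .$$
The first term gives the sum in (3.6), and the bounds above control the second. ∎

**Proposition 3.4.** *For every sequence of partners and every $k\ge0$,*
$$\int\kappa_\infty^k\,d\mu=\tfrac12\int_\Gamma\kappa_0^k\,ds .$$

*Proof.* Set
$$\delta=\frac1{10(M+4)},\qquad B=\omega^{1-\delta},\qquad v=\varepsilon h^2,\qquad\psi=\psi_{M+2}.$$
Let $\gamma$ parametrize $\partial\tilde D_\omega$ by arclength. On each component write $\gamma=\gamma_0+V$, where $V$ consists of the Fourier modes of frequency greater than $B$. We compare $\gamma$ with $\gamma_0$ along the path $\gamma_t=\gamma_0+tV$.

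*The size of $V$.* Differentiate $\gamma''=-\kappa\nu$ and use (3.2) with the Gagliardo–Nirenberg inequalities. For $l\ge M+2$ this gives
$$(h\partial_s)^{l+2}\gamma=-v\psi_l\nu+O(hv)\quad\text{in }L^2 .$$
By Lemma 3.2, $\|X(h\partial_s)^{M+4}\gamma\|=O(hv)$. On frequencies $|\xi|>B$ we have $|h\xi|^{-M-4}\le\omega^{1/10}$, so $\|XV\|=O(h^{9/10}v)$. Since $4$ divides $M$, a comparison of Fourier coefficients gives
$$\|V-(h\partial_s)^{M+4}\gamma\|\le C\|XV\|+C\|X(h\partial_s)^{M+4}\gamma\|.$$
In summary,

$$\|XV\|+\|V+v\psi\nu\|=O(h^{9/10}v),\qquad\|V^{(l)}\|=O(v\omega^l)\quad(l\ge0). \tag{3.7}$$

In particular the curves $\gamma_t$, $0\le t\le1$, are bounded in $C^{M+1}$ and bound domains in $\mathcal D_{2j}$. Their speed is $1+O(h^M)$, so (3.7) is unaffected if $X$ is taken with respect to arclength on $\gamma_t$.

*The endpoint $t=0$.* Let $z=i\omega+\zeta\omega^{1/3}$, with $\zeta$ fixed and large enough for Proposition 2.1. For the domain bounded by $\gamma_t$, put
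$$R(z,t)=N(z)-\sum_{m<m_0}z^{1-m}I_m .$$
By Bernstein's inequality, Proposition 2.1 applies to $\gamma_0$ with our value of $B$. Together with (2.5) and (2.7), it shows that $R(z,0)$ and $\partial_tR(z,0)$ are $O(\omega^{4-\delta m_0})$. Fix $m_0$ so that this is $O(v^2)$. Then

$$R(z,1)=\int_0^1(1-t)\,\partial_t^2R(z,t)\,dt+O(v^2). \tag{3.8}$$

*The second derivative.* We first check that $w=z+O(1)$ in $C^2$ on every $\gamma_t$. Proposition 2.1, with $B=1$ and $30$ terms, leaves a remainder $O(\omega^{-27})$ in $C^0$. The resolvent bound and elliptic regularity show that this remainder is $O(\omega^{10})$ in $C^4$. Interpolation gives the assertion.

Now (2.6) and (3.7) give
$$\partial_t^2R=2\int w\varphi\,\Lambda(w\varphi)\,ds-Q_t(z)+O(v^2\omega^2),$$
where
$$Q_t(z)=2z^3\int\varphi^2ds+\sum_{m<m_0}z^{1-m}\partial_t^2I_m .$$
The integrand of $I_m$ is a sum of terms $a(\gamma_t')\prod\gamma_t^{(1+l_i)}$, with $a$ smooth and $\sum l_i=m$. Since $\|\gamma_t^{(1+l)}\|_\infty=O(\omega^l)$, (3.7) gives $\partial_t^2I_m=O(v^2\omega^{m+2})$. Hence $dQ_t/dz=O(v^2\omega^2)$ when $|z|\asymp\omega$. If $z_1$ and $z_2$ correspond to $\zeta$ and $4\zeta$, we conclude that
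$$Q_t(z_1)-Q_t(z_2)=O(v^2\omega^{7/3}).$$

By (3.7), the function $f=w\varphi/(zv)$ satisfies the hypotheses of Lemma 3.3, and $\|f+\psi\|\to0$. Substituting (3.6) into (3.8), we obtain
$$\frac{R(z_2,1)-R(z_1,1)}{v^2\omega^{8/3}}=\sum_{k<k_0}a_k(1-2^{1-3k})\,\beta^{1-3k}\int\kappa_\infty^k\,d\mu+O(|\beta|^{1-3k_0})+o(1).$$

The left side is the same for $\tilde D_\omega$ and $D_\omega$. Subtract the two formulas, let $\omega\to\infty$, and then let $\zeta\to\infty$. Since $a_k(1-2^{1-3k})\neq0$, the moments of order less than $k_0$ agree. As $k_0$ is arbitrary, the proof is complete. ∎

For a closed curve $\Gamma$, let $\lambda_\Gamma$ be the probability distribution of its curvature with respect to normalized arclength. A compactly supported measure is determined by its moments. So Proposition 3.4 and the last part of Lemma 3.2 give:

**Corollary 3.5.** *For every sequence of partners, $\lambda_\Gamma$ is a convex combination of the curvature distributions of the components of the limiting boundary.*

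## 4: Proof of Theorem 1.1

We begin with the conditions on the boundary that we will need.

**Definition 4.1.** A domain is *nondegenerate* if:

(a) $\kappa'$ has no zero in common with $\kappa''$, and none in common with $\kappa'''$;

(b) for distinct boundary points $p,q$ and real $r$ with $r\kappa(p)\ne1$, the jet $(\kappa,\kappa',\kappa'',\kappa''')$ at $q$ differs from the jet of the parallel curve $x-r\nu(x)$ at the point corresponding to $p$, whichever orientations and normals are used.

A failure of (a) imposes two conditions on one variable, and a failure of (b) imposes four conditions on three variables. By Thom's multijet transversality theorem [GG, Theorem II.4.13], nondegeneracy is generic.

Let $D$ be nondegenerate. By (a), and by (b) with $r=0$, the jet $(\kappa,\kappa',\kappa'',\kappa''')$ embeds two copies of $\partial D$, one for each orientation, in $\mathbb R^4$.

Call $y$ a *simple value* if it is a regular value of $\kappa$ and $|\kappa'|$ is one-to-one on $\kappa^{-1}(y)$. The simple values form an open set with countable complement. Indeed, near a regular value each branch satisfies an equation $|\kappa'|=p_i(\kappa)$. If the zeros of $p_i-p_l$ accumulated there for some $i\ne l$, two distinct points would have the same jet up to orientation.

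**Lemma 4.2.** *Let $\Phi(D,\Gamma,\tilde D)\ge0$ be a continuous function of two domains and a component $\Gamma$ of $\partial D$. Suppose that for every nondegenerate $D_0$, every component $\Gamma$ and every $M$ as in Section 3, there is a sequence marked on $\Gamma$ such that $\Phi(D_\omega,\Gamma,\tilde D_\omega)\to0$ for all large $j$ and all sequences of partners. Then, for generic $D$, $\Phi(D,\Gamma,\tilde D)=0$ for every component $\Gamma$ and every partner $\tilde D$.*

*Proof.* Work in an open subset of $\mathcal D$ on which the components can be labelled. Fix a label and integers $j,k$. Consider the set of $D$ such that $\Phi<1/k$ for all partners in $\mathcal D_j$. It is open by Corollary 2.3.

It is also dense. Any nonempty open set contains a nondegenerate $D_0$, and it contains $D_\omega$ for large $\omega$ if $M$ is large. By hypothesis these $D_\omega$ eventually belong to our set. Now intersect over all labels, $j$ and $k$. ∎

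The *signature* of a curve or union of curves $\Gamma$ is the set $\Sigma(\Gamma)=\{(\kappa(s),|\kappa'(s)|)\}\subset\mathbb R^2$.

**Proposition 4.3.** *For generic $D$, every partner $\tilde D$ satisfies $\Sigma(\partial D)\subset\Sigma(\partial\tilde D)$.*

*Proof.* First let $\Phi$ be the Wasserstein distance from $\lambda_\Gamma$ to the convex hull of the distributions $\lambda_{\tilde\Gamma}$, where $\tilde\Gamma$ runs through the components of $\partial\tilde D$. Corollary 3.5 and Lemma 4.2 give a residual set $\mathcal G_1$ on which

$$\lambda_\Gamma\in\operatorname{conv}\{\lambda_{\tilde\Gamma}\}\quad\text{for every component }\Gamma\text{ and every partner }\tilde D. \tag{4.1}$$

We apply Lemma 4.2 again. This time $\Phi$ is the greatest distance from a point of $\Sigma(\Gamma)$ to $\Sigma(\partial\tilde D)$, and we choose the marked sequence in $\mathcal G_1$.

Suppose that $\Phi$ does not tend to zero along some sequence of partners. After passing to a subsequence, there is $s_0\in\Gamma$ such that $(\kappa_0(s_0),|\kappa_0'(s_0)|)$ is not in the limiting signature. This condition is open in $s_0$. By Sard's theorem we may assume that $y_0=\kappa_0(s_0)$ is a simple value of $\kappa_0$ and a regular value of $\kappa_\infty$.

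Let $S$ be the inverse of $\kappa_0$ near $s_0$. Let $\chi\ge0$ be a bump function at $y_0$ with small support, and put
$$F(y)=\chi(y)\,e^{-i\omega S(y)} .$$

For $D_\omega$, (3.1) gives
$$L\int F\,d\lambda_\Gamma=\int_\Gamma F(\kappa_0)\,ds+\varepsilon\int_\Gamma F'(\kappa_0)\cos\omega s\,ds+O(\omega^2\varepsilon^2).$$
The phase $S(\kappa_0(s))$ has nonzero derivative, so the first integral is $O(\omega^{-\infty})$. On the branch through $s_0$ this phase equals $s$. On the other branches its derivative stays away from $\pm1$, because $y_0$ is simple. Hence

$$\Big|\int F\,d\lambda_\Gamma\Big|\ge c\,\omega\varepsilon\qquad\text{for some }c>0. \tag{4.2}$$

On a component of $\partial\tilde D_\omega$ write $\kappa=\kappa^\flat+g$, where $g$ consists of the modes of frequency greater than $B=\omega^{1-\delta}$, with $\delta$ as in Proposition 3.4. By Lemma 3.2,
$$\|g\|=O(\omega^{1/10}\varepsilon),\qquad\|Xg\|=O(h^{9/10}\varepsilon).$$
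By Taylor's formula,
$$\int F(\kappa)\,ds=\int F(\kappa^\flat)\,ds+\int F'(\kappa^\flat)\,g\,ds+o(\omega\varepsilon).$$

Let $\phi=S(\kappa^\flat)$. By the choice of $s_0$, the derivative $\phi'$ stays away from $0$ and $\pm1$ on the support of $\chi(\kappa^\flat)$. Each further derivative costs at most $O(B)$. So each integration by parts in the first integral gains $\omega^{-\delta}$, and that integral is $O(\omega^{-\infty})$.

Next, $F'(\kappa^\flat)=\omega ae^{-i\omega\phi}$ with $a$ bounded in $C^2$, and
$$ae^{-i\omega\phi}=X\Big(\frac{a\,e^{-i\omega\phi}}{\phi'^2-1}\Big)+O(h).$$
The second integral is therefore $O(\omega\|Xg\|+\|g\|)=o(\omega\varepsilon)$. Thus $\int F\,d\lambda_{\tilde\Gamma}=o(\omega\varepsilon)$ for every component $\tilde\Gamma$. This contradicts (4.1) and (4.2). ∎

**Corollary 4.4.** *For generic $D$ and every partner $\tilde D$, there is a bijection $\partial\tilde D\to\partial D$ preserving arclength and signed curvature.*

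*Proof.* Let $D$ be nondegenerate and as in Proposition 4.3. Let $\tilde\kappa$ be the curvature of $\partial\tilde D$. The simple values of $\kappa$ that are regular for $\tilde\kappa$ form an open set $Y$ of full measure. For $y\in Y$, the inclusion of signatures gives
$$\sum_{\tilde\kappa(s)=y}\frac1{|\tilde\kappa'(s)|}\ \ge\ \sum_{\kappa(s)=y}\frac1{|\kappa'(s)|}.$$
Over $Y$, the right side integrates to the perimeter of $D$, and the left side to at most the perimeter of $\tilde D$. These perimeters are equal. Hence $\tilde\kappa^{-1}(Y)$ has full measure, and for each $y\in Y$ the two fibres correspond bijectively, with equal values of $|\kappa'|$.

Near a point of $\tilde\kappa^{-1}(Y)$, the function $\tilde\kappa$ therefore solves the same equation $|\kappa'|=p_i(\kappa)$ as a branch of $\kappa$. So it agrees with that branch up to translation and reversal of $s$. By continuity, every jet of $\tilde\kappa$ lies on the embedded jet curve of $\partial D$. This defines a smooth map $\partial\tilde D\to\partial D$ that preserves curvature and has unit speed on a dense set, hence everywhere. It is a covering of its image, and it is bijective over $\kappa^{-1}(Y)$. It is therefore a bijection. ∎

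This proves Theorem 1.1 for simply connected $D$. It remains to locate the holes.

Let $\Gamma_0,\dots,\Gamma_b$ be the components of $\partial D$, with $\Gamma_0$ the outer one. Call a tuple $T=(T_0,\dots,T_b)$ of Euclidean isometries *admissible* if the curves $T_i\Gamma_i$ are disjoint and bound a domain $D_T$ with outer curve $T_0\Gamma_0$. Corollary 4.4 says that every partner of a generic $D$ is of the form $D_T$. Writing $w_T$ for the flux of $D_T$, set
$$H_z(x)=w(x)^2-w_T(T_ix)^2,\qquad x\in\Gamma_i,\quad z>0 .$$

**Lemma 4.5.** *If $D$ is nondegenerate and the $T_i$ are not all equal, then the functions $H_z$ span an infinite dimensional space.*

*Proof.* Suppose not. Then the functions $z\mapsto H_z(x)$ also span a finite dimensional space. Functions with distinct exponential decay rates are linearly independent, so
$$r(x)=-\limsup_{z\to\infty}z^{-1}\log|H_z(x)|$$
takes only finitely many values.

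Call $\Gamma_i$ and $\Gamma_l$ equivalent if $T_i=T_l$. Among all pairs of points on inequivalent components, in $D$ and in $D_T$, choose a pair at least distance. By symmetry we may assume that it lies on $\partial D$. Let $x_0$ be one point of the pair and let $\mathcal C$ be the class of its component. Move $D_T$ so that $T_i$ is the identity on $\mathcal C$. For $x$ on a curve of $\mathcal C$, let $d(x)$ and $d_T(x)$ be the Euclidean distances from $x$ to the remaining components in $D$ and in $D_T$.

The curves of $\mathcal C$ bound a region, possibly unbounded, containing both $D$ and $D_T$. Let $U$ be the bounded solution of $\Delta U=z^2U$ there with boundary value $1$. Put $p=u-U$ and $p_T=u_T-U$. These are positive solutions vanishing on $\mathcal C$. For large $z$ they lie between $\frac12$ and $1$ on the remaining components. On $\mathcal C$,
$$H_z=(2z+O(1))\,(\partial_\nu p-\partial_\nu p_T).$$

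We use an estimate of Varadhan type [V]:

$$|\partial_\nu p(x)|\le e^{-z(d(x)+o(1))}, \tag{4.3}$$

with equality if some shortest segment from $x$ has its interior in $D$ and is transversal to $\partial D$ at $x$.

For the upper bound, compare $p$ with the radial solution on the disc of radius $d(x)$ about $x$, and apply the boundary gradient estimate at scale $1/z$. For the lower bound, remove pieces of length $\eta$ from the two ends of the segment and surround the rest by a rectangle in $D$ of small width $\eta'$. There compare $p$ with a multiple of
$$\sinh\!\big(t_1\sqrt{z^2+\pi^2/\eta'^2}\big)\cos(\pi t_2/\eta'),$$
where $t_1$ runs along the segment and $t_2$ across it. Along the end pieces, Harnack's inequality $|\nabla\log p|\le C(z+\operatorname{dist}(\cdot,\partial D)^{-1})$ and Hopf's lemma at scale $1/z$ lose at most a factor $e^{-C\eta z}$. Letting $\eta\to0$ proves the claim.

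By minimality, every shortest segment from $x_0$ has its interior in $D$ and is normal to the boundary at both ends. So equality holds in (4.3) on a small arc about $x_0$. The same is true for $p_T$, unless $d_T(x_0)>d(x_0)$, in which case $d_T>d$ near $x_0$. In either case, on a small arc, $r=\min(d,d_T)$ wherever $d\ne d_T$.

Suppose first that $d\not\equiv d_T$ on this arc. Since $r$ takes finitely many values, one of $d,d_T$ is constant on a subarc. The nearest points then lie along the normals, so they trace a parallel curve inside another component. As $\kappa$ is not constant on any arc, part of this parallel curve is regular. This contradicts Definition 4.1(b).

Suppose instead that $d\equiv d_T$ on the arc. Where $d$ is differentiable, $d$ and $d'$ determine the nearest point, which is therefore the same in $D$ and $D_T$. Distinct points $x$ have distinct nearest points, since $x$ lies on the normal line at its nearest point. Thus, for some $\Gamma_k,\Gamma_l\notin\mathcal C$, the curves $\Gamma_k$ and $T_l\Gamma_l$ share uncountably many points, with the two domains on the same side.

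At an accumulation point of this set that belongs to the set, the curves have contact of infinite order. By Definition 4.1(b), $k=l$ and $T_l$ fixes the point and its normal vector. By Definition 4.1(a), $T_l$ is not the reflection in the normal line. So $T_l$ is the identity, contradicting $\Gamma_l\notin\mathcal C$. ∎

*Proof of Theorem 1.1.* Consider the pairs $(D,T)$ with $T$ admissible and the $T_i$ not all equal. They form an open set, which is a countable union of products $\mathcal U\times\mathcal T$ with $\mathcal U$ open and $\mathcal T$ compact. Let $Z$ be the set of $D\in\mathcal U$ such that $D_T$ is a partner of $D$ for some $T\in\mathcal T$. It is closed in $\mathcal U$. By Corollary 4.4, it suffices to show that no nondegenerate $D$ is an interior point of $Z$.

Let $D^\varphi$ be the domain obtained from $D$ by a normal displacement $\varphi$. By (2.5), the derivative in $\varphi$ of
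$$N_{D^\varphi}(z)-N_{(D^\varphi)_T}(z)$$
at $\varphi=0$ is $\varphi\mapsto-\int H_z\varphi\,ds$. By Lemma 4.5 and compactness of $\mathcal T$, we can choose finitely many values of $z$ and a finite dimensional space $\mathcal V$ of displacements such that these derivatives have rank greater than $3(b+1)$ on $\mathcal V$, for every $T\in\mathcal T$. This persists for small $\varphi$ and nearby $T$.

The tuples $T$ form a manifold of dimension $3(b+1)$. So the pairs $(\varphi,T)$ that give partners lie, locally, in a submanifold of dimension less than $\dim\mathcal V$. Its projection to $\mathcal V$ has measure zero. Hence $D^\varphi\notin Z$ for arbitrarily small $\varphi$. ∎

## 5: Proof of Theorem 1.2

Identify $\mathbb R^8$ with pairs of quaternions. Let $L_0(a,b)=(a,-b)$, and let $L_1,\dots,L_4$ be the maps $(a,b)\mapsto(qb,\bar qa)$ for $q=1,\mathbf i,\mathbf j,\mathbf k$. These are anticommuting symmetric involutions, and $L_0L_1\cdots L_4=-I$.

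On $\mathbb R^n=\mathbb R^8\oplus\mathbb R^8\oplus\mathbb R^{n-16}$, let $\Pi$ be the projection onto the first two summands. Put
$$C_i^\pm=L_i\oplus(\pm L_i)\oplus0,\qquad\pi^\pm(x)=\big(\langle C_i^\pm x,x\rangle\big)_{0\le i\le4},$$
and define

$$D^\pm=\{x:\ |x|^2+t\,|\pi^\pm(x)|^2<1\}. \tag{5.1}$$

For small $t>0$ these domains are strictly convex and close to the unit ball.

**Lemma 5.1.** $\operatorname{mspec}(D^+)=\operatorname{mspec}(D^-)$.

*Proof.* Let $a=|x|^2$, $b=|\Pi x|^2$ and $Y^\pm=(a,b,\pi^\pm)$. For either sign,
$$\Delta a=2n,\qquad\Delta b=32,\qquad\Delta\pi_i=0,\qquad|\nabla a|^2=4a,\qquad\nabla a\cdot\nabla b=|\nabla b|^2=4b,$$
$$\nabla a\cdot\nabla\pi_i=\nabla b\cdot\nabla\pi_i=4\pi_i,\qquad\nabla\pi_i\cdot\nabla\pi_l=4\delta_{il}\,b .$$
So there is one operator $\mathcal L$ on polynomials in seven variables, not increasing degree, such that $\Delta(p\circ Y^\pm)=(\mathcal Lp)\circ Y^\pm$ for both signs.

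Start Brownian motion at the origin. By the Markov property, the joint moments of the process $Y^\pm(W_s)$ at any finite set of times are computed from $e^{s\mathcal L/2}$, and so do not depend on the sign. These random variables are quadratic in Gaussians, so their moments determine their law. Hence the two continuous processes have the same law.

If $\tau$ is the exit time of $s\mapsto W_{1+s}$ from $D^\pm$, then
$$A_k=E\big[(2\pi)^{n/2}e^{|W_1|^2/2}\,1_{\{W_1\in D^\pm\}}\,\tau^k\big].$$
By (5.1), the random variable inside is the same functional of $Y^\pm(W_s)$ for both signs. ∎

*Proof of Theorem 1.2.* It remains to separate the spectra. Let $\lambda$ be the lowest Dirichlet eigenvalue of the unit ball with angular degree two. No other angular degree has this eigenvalue. Indeed, first Bessel zeros increase with the order, and the Bessel recurrence shows that orders differing by one or two have no common positive zero. The eigenfunctions are therefore a fixed radial function times $\langle Sx,x\rangle$, with $S$ symmetric and traceless.

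The boundary of $D^\pm$ is the radial graph of $1-\frac t2|\pi^\pm|^2+O(t^2)$. By Hadamard's formula for a multiple eigenvalue (cf. [HP]), the eigenvalues of $D^\pm$ near $\lambda$ are $\lambda+ct\,q_l^\pm+o(t)$. Here $c>0$ does not depend on the sign, and the $q_l^\pm$ are the eigenvalues, relative to $\operatorname{tr}S^2$, of the quadratic form
$$Q^\pm(S)=E\big[\,|\pi^\pm(W_1)|^2\,\langle SW_1,W_1\rangle^2\big].$$
Wick's formula gives

$$Q^\pm(S)=320\operatorname{tr}S^2+160\operatorname{tr}(\Pi S^2)+16\sum_i\operatorname{tr}(C_i^\pm SC_i^\pm S)+8\sum_i(\operatorname{tr}C_i^\pm S)^2. \tag{5.2}$$

Let $\mathcal S$ be the space of traceless symmetric matrices with $S=\Pi S\Pi$. Its orthogonal complement consists of the matrices for which $\Pi S\Pi$ is a multiple of $\Pi$. By (5.2), the two subspaces are also orthogonal for $Q^\pm$, and $Q^+=Q^-$ on the complement.

On $\mathcal S$, the five maps $S\mapsto C_i^+SC_i^+$ are commuting self-adjoint involutions. Their product is the identity, because $C_0^+\cdots C_4^+=-\Pi$. On a joint eigenvector at most four of them can equal $-1$, so their sum is at least $-3$. Hence
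$$Q^+(S)\ge432\operatorname{tr}S^2\quad\text{for all }S\in\mathcal S .$$

On the other hand, the matrix $S(x_1,x_2,x_3)=(x_2,x_1,0)$ lies in $\mathcal S$ and anticommutes with every $C_i^-$. For this matrix, $Q^-(S)=400\operatorname{tr}S^2$. So the lists $q_l^+$ and $q_l^-$ differ, and $\operatorname{spec}(D^+)\ne\operatorname{spec}(D^-)$ for all small $t>0$. ∎

## References

[B] V. Boulard, *Generic non-vanishing of Dirichlet eigenfunction averages and absence of symmetries*, arXiv:2606.11787.

[BB] R. Balian and C. Bloch, *Distribution of eigenfrequencies for the wave equation in a finite domain I*, Ann. Physics 60 (1970).

[BDK] M. van den Berg, E. B. Dryden and T. Kappeler, *Isospectrality and heat content*, Bull. London Math. Soc. 46 (2014), 793–808.

[BG] M. van den Berg and P. Gilkey, *Heat content asymptotics of a Riemannian manifold with boundary*, J. Funct. Anal. 120 (1994), 48–71.

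[BGK] M. van den Berg, P. Gilkey and K. Kirsten, *Growth of heat trace and heat content asymptotic coefficients*, arXiv:1105.1762.

[CCG] Y. Chitour, J.-M. Coron and M. Garavello, *On conditions that prevent steady-state controllability of certain linear partial differential equations*, Discrete Contin. Dyn. Syst. 14 (2006).

[COSTH] E. Calabi, P. Olver, C. Shakiban, A. Tannenbaum and S. Haker, *Differential and numerically invariant signature curves applied to object recognition*, Int. J. Comput. Vision 26 (1998).

[EGW] R. Endo, K. Gittins and J. Walker, *Inverse problems and continuity of heat content coefficients*, arXiv:2610.32613.

[FKM] D. Ferus, H. Karcher and H.-F. Münzner, *Cliffordalgebren und neue isoparametrische Hyperflächen*, Math. Z. 177 (1981); English translation, arXiv:1112.2780.

[G] P. Gilkey, *Heat content, heat trace, and isospectrality*, arXiv:0802.2948.

[GG] M. Golubitsky and V. Guillemin, *Stable Mappings and Their Singularities*, Springer, 1973.

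[HP] A. Henrot and M. Pierre, *Shape Variation and Optimization*, European Mathematical Society, 2018.

[MeM] R. Meyerson and P. McDonald, *Heat content determines planar triangles*, Proc. Amer. Math. Soc. 145 (2017), 2739–2748.

[MM] P. McDonald and R. Meyers, *Dirichlet spectrum and heat content*, J. Funct. Anal. 200 (2003); arXiv:math/0205098.

[OPS] B. Osgood, R. Phillips and P. Sarnak, *Compact isospectral sets of surfaces*, J. Funct. Anal. 80 (1988).

[R] M. Radeschi, *Clifford algebras and new singular Riemannian foliations in spheres*, arXiv:1401.2546.

[S] A. Savo, *Heat flow, heat content and the isoparametric property*, arXiv:1406.2835.

[V] S. R. S. Varadhan, *On the behavior of the fundamental solution of the heat equation with variable coefficients*, Comm. Pure Appl. Math. 20 (1967).
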